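# The cyclotomic trace in homotopy and isotopy calculi

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the embedding calculus tower for concordances of a manifold $M$ with a tower from homotopy calculus. In a stable range, its $k$-th stage is given by the $k$-th Goodwillie approximation to Waldhausen's $K$-theory, expanded at $M$ and evaluated at the empty set. The limit of the stable tower is topological cyclic homology, and the evaluation map is the cyclotomic trace. This holds integrally and for every fundamental group. As a consequence, in the stable range embedding calculus detects the homotopy groups of diffeomorphism groups of simply connected spin manifolds up to a finite kernel.

## 1. Introduction

Kosanović [Ko] compares the homotopy calculus of functors with the calculus of embeddings, which she calls isotopy calculus, through a Lie structure shared by their layers. Two questions lie behind such a comparison. Can the towers themselves be identified? And what is the limit of the isotopy tower when it does not converge? In homotopy calculus, the limit for the identity functor is the nilpotent completion [AK]. In isotopy calculus, the main nonconvergent case is codimension zero, where embeddings are diffeomorphisms.

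We answer both questions for concordances (pseudoisotopies) in the stable setting. Theorem A concerns homotopy calculus, Theorem B concerns isotopy calculus, and Theorem C connects them. Earlier work is discussed in Remark 1.4.

Throughout, $M$ is a compact connected smooth manifold of dimension $d\geq 3$, possibly with boundary. All limits, fibres and cofibres are homotopical.

### 1.1. Homotopy calculus

Let $A(X)$ and $TC(X)$ be the algebraic $K$-theory and the integral topological cyclic homology of $\mathbb S[\Omega X]$, summed over the components of $X$. Put
$$Wh(X)=\operatorname{cofib}\big(\Sigma^\infty_+X\to A(X)\big),\qquad Wh^{TC}(X)=\operatorname{cofib}\big(\Sigma^\infty_+X\to TC(X)\big).$$
The cyclotomic trace induces a map $\mathrm{trc}\colon Wh(X)\to Wh^{TC}(X)$.

As a functor of spaces over $M$, the spectrum $Wh$ has a Taylor tower $\{P_kWh\}$, which converges when $X\to M$ is $2$-connected. We evaluate it far outside this range, at $X=\emptyset$, and set
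$$Q_k(M)=\operatorname{cofib}\big(P_kWh(\emptyset)\to Wh(M)\big).$$
These spectra form a tower under $Wh(M)$ that depends only on the homotopy type of $M$.

**Theorem A.** *There is an equivalence $\lim_kQ_k(M)\simeq Wh^{TC}(M)$, under which the map from $Wh(M)$ is the cyclotomic trace.*

### 1.2. Isotopy calculus

Let $C(M)$ be the group of diffeomorphisms of $M\times I$ fixed near $M\times0\cup\partial M\times I$. For a submanifold $V\subseteq M$, restriction to $V\times I$ gives a point in the space $CE(V,M)$ of concordance embeddings, and $CE(M,M)=C(M)$.

Let $\mathcal D_k$ be the poset of submanifolds $U\subseteq M$ that are the disjoint union of a collar of $\partial M$ and at most $k$ discs of dimension $d$. The stages of the isotopy tower are
$$T_kC(M)=\lim_{U\in\mathcal D_k}CE(U,M),\qquad T_\infty C(M)=\lim_kT_kC(M).$$
Thus the evaluation map $C(M)\to T_kC(M)$ records, coherently, what a concordance does to all collections of at most $k$ vertical arcs.

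Crossing repeatedly with an interval gives stable versions $\mathcal C(M)$ and $\mathcal{CE}(U,M)$, and hence a stable tower $T_k\mathcal C(M)$. By Waldhausen's theorem, $\mathcal C(M)\simeq\Omega^{\infty+2}Wh(M)$.

**Theorem B.**

1. *There is an equivalence $T_\infty\mathcal C(M)\simeq\Omega^{\infty+2}Wh^{TC}(M)$, under which the evaluation map $\mathcal C(M)\to T_\infty\mathcal C(M)$ is the cyclotomic trace.*
2. *There is a map of towers under $C(M)$,*
$$T_kC(M)\longrightarrow\Omega^{\infty+2}Q_k(M),$$
*which is $(d-2k-3)$-connected on the $k$-th stage.*

This tells us what the tower can see. Write $\mathrm{trc}(x)\in\pi_{i+2}Wh^{TC}(M)$ for the trace of a class $x\in\pi_iC(M)$.

**Corollary 1.1.**

1. *If $\mathrm{trc}(x)\neq0$, then $x$ is nontrivial in $\pi_iT_\infty C(M)$. If $\mathrm{trc}(x)=0$, then $x$ is trivial in $\pi_iT_kC(M)$ whenever $i<d-2k-3$.*
2. *If $M$ is simply connected and $i\geq1$ is in the concordance stable range, then $\pi_iC(M)\to\pi_iT_\infty C(M)$ has finite kernel.*

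The next statement concerns the usual embedding calculus for diffeomorphisms.

**Corollary 1.2.** *Fix $i\geq1$. For all sufficiently large $n$ and every compact simply connected spin $n$-manifold $N$, the map*
$$\pi_i\mathrm{Diff}_\partial(N)\longrightarrow\pi_iT_\infty\mathrm{Emb}_\partial(N,N)$$
*has finite kernel.*

In particular, embedding calculus detects the Farrell–Hsiang classes in $\pi_{4j-1}\mathrm{Diff}_\partial(D^n)$, $n$ odd, which come from Borel's classes in $K_{4j+1}(\mathbb Z)$. The detection happens through torsion of growing order (Remark 5.2). The tower also detects Whitehead torsion (Proposition 5.1).

### 1.3. A bridge

We pass between the two calculi by taking complements. Let $V^c$ be the closure of $M\setminus V$. A homotopy functor $F$ on spaces over $M$ gives a contravariant functor of submanifolds,
$$F^c(V)=F(V^c),$$
which has an isotopy tower $T_kF^c$. Note that $F^c(M)=F(\emptyset)$. Analyticity and its constant are recalled in §2.1.

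**Theorem C.**

1. *Let $F$ be a spectrum-valued functor on spaces over $M$ that is $1$-analytic with constant $q$. There is a natural map of towers*
$$T_kF^c(V)\longrightarrow P_kF(V^c).$$
*It is $(d-2k-1+q)$-connected on the $k$-th stage, and an equivalence in the limit.*
2. *For $F=TC$ and $F=Wh^{TC}$ the isotopy tower converges in codimension zero: $T_\infty F^c(M)\simeq F(\emptyset)=0$.*

We deduce two of the statements above now. Theorem B(2) is proved in §5.1.

*Proof of Theorem A.* Put $\overline F(V)=\operatorname{cofib}(F(V^c)\to F(M))$. Constant functors agree with all their approximations, so Theorem C applies to $\overline F$ as well. Consider the commutative diagram
$$\begin{array}{ccccc}
Wh(M)&\longrightarrow&T_\infty\overline{Wh}(M)&\overset{a}{\longrightarrow}&\lim_kQ_k(M)\\
\downarrow{\scriptstyle \mathrm{trc}}&&\downarrow{\scriptstyle b}\\
Wh^{TC}(M)&\overset{c}{\longrightarrow}&T_\infty\overline{Wh^{TC}}(M).
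\end{array}\tag{1}$$
The map $a$ is an equivalence by Theorem C(1), and $c$ is one by Theorem C(2). Since $d\geq3$, removing discs from $M$ changes neither $\pi_0$ nor $\pi_1$. By the Dundas–Goodwillie–McCarthy theorem (§2.4), the map $\overline{Wh}(U)\to\overline{Wh^{TC}}(U)$ is therefore an equivalence for every $U\in\mathcal D_k$. Hence $b$ is an equivalence. ∎

*Proof of Theorem B(1).* By §2.3 there is a natural equivalence $\mathcal{CE}(V,M)\simeq\Omega^{\infty+2}\overline{Wh}(V)$. Apply $\Omega^{\infty+2}$, which commutes with limits, to the square in (1). ∎

**Remark 1.3.** The range in Theorem B(2) shrinks as $k$ grows. We therefore do not compute the unstable limit $T_\infty C(M)$ in a fixed dimension. We show that the trace factors through it, which is what the corollaries need. We expect $T_\infty C(M)\to T_\infty\mathcal C(M)$ to be roughly $d$-connected, but do not prove this.

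**Remark 1.4.** The case $k=1$ of Theorem B(2) is essentially Goodwillie's computation of the first derivative of pseudoisotopy theory [G1]. Links between Taylor towers of $K$-theory and trace invariants go back to Goodwillie [G4], and were developed by Lindenstrauss and McCarthy [LM]. Applying manifold calculus to complements is an idea of Tillmann and Weiss [TW], who treat the identity functor in codimension at least three. In those codimensions Muñoz-Echániz [ME] describes embedding spaces by relative $K$-theory in a range.

The expectation that embedding calculus should be related to trace methods is also not new. Krannich and Kupers [KK] prove that its failure to converge in codimension zero depends only on the dimension and the tangential $2$-type, in close analogy with the Dundas–Goodwillie–McCarthy theorem. Naef–Safronov [NSa] and Kenigsberg–Porcelli [KP] find the Dennis trace of Whitehead torsion in the string coproduct. I know of no earlier proof of Theorems A–C.

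**Outline.** In §2 we state the results that we use. In §3 we study cubes of complements and prove Theorem C(1). In §4 we approximate free loop spaces by spaces of punctured loops and prove Theorem C(2). In §5 we return to concordances and diffeomorphisms.

## 2. Background

A spectrum is *$m$-connective* if its homotopy groups vanish below degree $m$. A map of spectra is *$m$-connected* if its fibre is $m$-connective, and a map of spaces is $m$-connected if its fibres are $(m-1)$-connected. A cube is *$m$-cartesian* if the map from its initial vertex to the limit of the other vertices is $m$-connected. The notion of an $m$-cocartesian cube is dual.

### 2.1. Homotopy functors

We use unbased spaces over $M$, including the empty space. A homotopy functor is *$n$-excisive* if it takes strongly cocartesian $(n+1)$-cubes to cartesian cubes. It is then $k$-excisive for all $k\geq n$. Every homotopy functor $F$ has $n$-excisive approximations $P_nF$, with $P_nF(M)\simeq F(M)$ [G3, §1].

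We call $F$ *$1$-analytic with constant $q$* if the following holds for all $n\geq0$. Whenever the initial edges of a strongly cocartesian $(n+1)$-cube are $m_0,\dots,m_n$-connected, with all $m_s\geq2$, the image of the cube under $F$ is $(q-n+\sum m_s)$-cartesian.

We need three results of Goodwillie, for spectrum-valued $F$.

* **(H1)** Suppose $F$ is $1$-analytic with constant $q$, and $X\to M$ is $m$-connected with $m\geq2$. Then $F(X)\to P_nF(X)$ is $((n+1)(m-1)+1+q)$-connected [G3, §1].
* **(H2)** The layer $D_nF=\operatorname{fib}(P_nF\to P_{n-1}F)$ has the form $\Lambda(X,\dots,X)_{h\Sigma_n}$. Here $\Lambda$ is symmetric, is $1$-excisive in each variable, and vanishes if some variable is $M$ [G3, §§3–4].
* **(H3)** The functor $Wh$ is $1$-analytic with constant $0$ [G2, §4]. This is the stable form of the multiple disjunction lemma [G0].

### 2.2. Isotopy functors

Let $\mathcal V$ be the poset of compact codimension zero submanifolds $V\subseteq M$ containing a neighbourhood of $\partial M$. An *isotopy functor* is a contravariant functor $G$ on $\mathcal V$, with values in spaces or spectra, that takes isotopy equivalences to equivalences. Set
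$$T_kG(V)=\lim_{U\in\mathcal D_k,\ U\subseteq\operatorname{int}V}G(U),$$
where the interior is taken as a subspace of $M$. This is Weiss's tower [W], indexed by compact submanifolds instead of their interiors.

Let $A_0,\dots,A_k\subseteq V$ be disjoint, each being a disc component of $V$ or a thickened cocore of a handle. Call $G$ *polynomial of degree $\leq k$* if all the resulting cubes
$$S\longmapsto G\Big(\,\overline{V\setminus\textstyle\bigcup_{s\in S}A_s}\,\Big),\qquad S\subseteq\{0,\dots,k\},\tag{2}$$
are cartesian. The next two lemmas are due to Weiss. We recall the arguments in order to match our conventions.

**Lemma 2.1.** *If $G$ is polynomial of degree $\leq k$, then $G\to T_kG$ is an equivalence.*

*Proof.* The functor $T_kG$ is polynomial of degree $\leq k$ and agrees with $G$ on $\mathcal D_k$ [W, §§4, 6, 10]. As in [W, Theorem 5.1], we induct on the top index $h$ of a handle decomposition of $V$ relative to $\partial M$, and then on the number of $h$-handles.

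If $h=0$ and there are more than $k$ discs, take $k+1$ of them as the $A_s$. If $h>0$, take $k+1$ parallel cocores of one $h$-handle. In both cases the induction hypothesis covers all vertices of (2) with $S\neq\emptyset$. The cubes for $G$ and $T_kG$ are both cartesian, so the claim holds for $V$. ∎

Given disjoint discs $B_1,\dots,B_j$ in the interior of $M$ and $S\subseteq\underline j=\{1,\dots,j\}$, let $U_S$ be the union of a small collar and the discs $B_s$ with $s\in S$.

**Lemma 2.2.** *Let $G\to G'$ be a map of isotopy functors. Suppose that for each $0\leq j\leq k$ and each choice of $j$ discs, the $(j+1)$-cube $G(U_\bullet)\to G'(U_\bullet)$ is $c_j$-cartesian. Then $T_kG(V)\to T_kG'(V)$ is $\min_j(c_j-jd)$-connected.*

*Proof.* Taking fibres over a point of $T_kG'(V)$ reduces the claim to the case $G'=*$. The fibres of $T_jG(V)\to T_{j-1}G(V)$ are spaces of sections over the space of unordered configurations of $j$ points in $V$, prescribed near the fat diagonal and near $\partial M$. The fibration in question has as its fibres the total fibres of the cubes $G(U_\bullet)$; see [W, §§8–10] and [GKW, §4].

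The base has dimension $jd$, and these total fibres are $(c_j-1)$-connected. So the section spaces are $(c_j-jd-1)$-connected. ∎

### 2.3. Concordances

For $V\in\mathcal V$, let $CE(V,M)$ be the space of embeddings $V\times I\to M\times I$ that are standard near $V\times0\cup\partial M\times I$, take $V\times1$ into $M\times1$, and have as complement an $h$-cobordism on $V^c$.

The last condition is automatic for $V=M$. It is also automatic for $V=U\in\mathcal D_k$, by excision and because arcs in $M\times I$ have codimension at least three. Moreover $CE(U,M)$ is connected, since homotopic arcs are isotopic in dimension at least four.

Let $H(X)$ be the space of $h$-cobordisms on a compact manifold $X$ that are trivialised over $\partial X$. It is covariant for codimension zero inclusions. Isotopy extension gives a fibre sequence
$$CE(V,M)\longrightarrow H(V^c)\longrightarrow H(M),\tag{3}$$
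natural in $V$ and compatible with stabilisation.

The stable parametrised $h$-cobordism theorem gives a natural equivalence $\mathcal H(X)\simeq\Omega^{\infty+1}Wh(X)$ [WJR, Theorem 0.1]; see [GIMM] for a coherent account of the functoriality of $\mathcal H$. Together with (3), this gives $\mathcal{CE}(V,M)\simeq\Omega^{\infty+2}\overline{Wh}(V)$.

For Theorem B(2) we use the following case of the multirelative stability theorem of Goodwillie, Krannich and Kupers.

**Theorem 2.3** ([GKK]). *Let $B,B_1,\dots,B_r$ be disjoint $d$-discs in the interior of $M$. For $S\subseteq\underline r$, let $M_S$ be obtained from $M$ by removing the interiors of the $B_s$, $s\in S$. Then for every $a\geq0$ the $(r+1)$-cube of stabilisation maps*
$$CE(B\times I^a,M_\bullet\times I^a)\longrightarrow CE(B\times I^{a+1},M_\bullet\times I^{a+1})$$
*is $(2d+a-5+r(d-2))$-cartesian.*

The general estimate in [GKK] is $2n-p-5+\sum_i(n-q_i-2)$, for submanifolds of an $n$-manifold whose handle dimensions $p,q_i$ relative to its boundary are at most $n-3$. Here $n=d+a$ and $p=q_i=a$.

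### 2.4. Traces

The spectra $A(X)$, $THH(X)$ and $TC(X)$, and the trace maps between them, are natural in the unbased space $X$. Indeed, they are invariants of the category of compact parametrised spectra over $X$ [BGT]. They vanish on $\emptyset$. We use the following facts.

* **(T1)** $THH(X)\simeq\Sigma^\infty_+LX$, naturally in $X$, with the circle acting by rotation of free loops [BHM; NS, §IV.3].
* **(T2)** There is a natural fibre sequence [NS, Corollary 1.5]
$$TC(X)\longrightarrow THH(X)^{hS^1}\longrightarrow\prod_{p\text{ prime}}\big(THH(X)^{tC_p}\big)^{hS^1}.$$
* **(T3)** Let $X\to Y$ be a map of connected spaces that induces an isomorphism on $\pi_1$. Then the trace induces an equivalence from the cofibre of $A(X)\to A(Y)$ to the cofibre of $TC(X)\to TC(Y)$. Hence the same holds for $Wh$ and $Wh^{TC}$.

Fact (T3) is the integral Dundas–Goodwillie–McCarthy theorem for $\mathbb S[\Omega X]\to\mathbb S[\Omega Y]$ [DGM, Theorem 7.0.0.2]. See [Ra] for a proof that uses (T2) as the definition of $TC$.

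## 3. Cubes and complements

For $U\in\mathcal D_k$, the manifold $M$ is obtained from $U^c$ by attaching a collar and some $d$-cells. So $U^c\to M$ is $(d-1)$-connected, however large $k$ is. The isotopy tower of $F^c$ thus only probes $F$ on spaces where the homotopy tower converges.

### 3.1. The limit

**Proposition 3.1.** *Consider homotopy functors from spaces over $M$ to spaces or spectra.*

1. *If $F$ is $n$-excisive, then $F^c\to T_kF^c$ is an equivalence for all $k\geq n$.*
2. *Let $\{F_r\}$ be a tower of functors under $F$, each excisive of some degree. Suppose that $F(X)\simeq\lim_rF_r(X)$ whenever $X\to M$ is $2$-connected. Then*
$$T_\infty F^c(V)\simeq\lim_rF_r(V^c)\qquad\text{for every }V\in\mathcal V.$$

*Proof.* (1) The complements of the submanifolds in (2) are the spaces $V^c\cup\bigcup_{s\in S}A_s$. Since the $A_s$ are disjoint, these form a strongly cocartesian cube. So $F^c$ is polynomial of degree $\leq k$, and Lemma 2.1 applies.

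(2) Since $d-1\geq2$, we have $F^c(U)\simeq\lim_rF_r^c(U)$ for all $U\in\mathcal D_k$. Limits commute with each other, so
$$T_\infty F^c(V)\simeq\lim_r\,\lim_k\,T_kF_r^c(V).$$
By (1), for fixed $r$ the inner tower is eventually constant with value $F_r(V^c)$. ∎

### 3.2. The stages

Let $F$ be spectrum-valued and $1$-analytic with constant $q$. Write $R_n=\operatorname{fib}(F\to P_nF)$. Fix $j$ disjoint discs and put $X_S=U_S^c$.

**Lemma 3.2.** *The total fibre of the $j$-cube $R_k(X_\bullet)$ is $((k+1)(d-2)+1+q)$-connective.*

*Proof.* By (H1), each $R_n(X_S)$ is $((n+1)(d-2)+1+q)$-connective. The cofibre sequence $R_n\to R_{n-1}\to D_nF$ then shows that $D_nF(X_S)$ is $(n(d-2)+1+q)$-connective.

We claim that the total fibre of $D_nF(X_\bullet)$ is a summand of the initial vertex $D_nF(X_{\underline j})$, and so satisfies the same bound. We have $X_{S\cup S'}=X_S\cap X_{S'}$ and $X_{S\cap S'}=X_S\cup X_{S'}$. Thus $X_\bullet$ is strongly cocartesian, with final vertex $X_\emptyset\simeq M$. A $1$-excisive functor $\ell$ that vanishes on $M$ therefore satisfies $\ell(X_S)\simeq\prod_{s\in S}\ell(X_{\{s\}})$. Applying this in each variable of the functor $\Lambda$ from (H2) gives
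$$\Lambda(X_S,\dots,X_S)\simeq\prod_{\phi\colon\underline n\to S}\Lambda\big(X_{\{\phi(1)\}},\dots,X_{\{\phi(n)\}}\big).$$
This equivalence is $\Sigma_n$-equivariant, and it turns the maps of the cube into projections. So the total fibre is the product over the surjections $\phi\colon\underline n\to\underline j$, which is an equivariant summand of the initial vertex. Taking homotopy orbits proves the claim.

For $N>k$, the functor $R_k$ is an iterated extension of $R_N$ and the layers $D_{k+1}F,\dots,D_NF$. By the claim, the total fibres for these layers satisfy the required bound. The total fibre of $R_N(X_\bullet)$ is at least $((N+1)(d-2)+1+q-j)$-connective, which also satisfies the bound for large $N$. ∎

*Proof of Theorem C(1).* The map of towers is
$$T_kF^c(V)\longrightarrow T_k(P_kF)^c(V)\overset{\sim}{\longleftarrow}P_kF(V^c),$$
where the equivalence comes from Proposition 3.1(1). By Lemmas 2.2 and 3.2, its connectivity is at least
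$$(k+1)(d-2)+1+q-kd=d-2k-1+q.$$
By (H1), the tower $F_r=P_rF$ satisfies the hypothesis of Proposition 3.1(2). The diagonal $r=k$ is cofinal in the double tower used there, so our map is an equivalence in the limit. ∎

**Example 3.3.** Take $M=D^d$ and let $F$ be the identity functor, which is $1$-analytic. If $V^c$ is connected, Proposition 3.1 and [AK] give
$$T_\infty F^c(V)\simeq P_\infty F(V^c)\simeq\mathbb Z_\infty(V^c).$$
So for the complement of a link of codimension two, the isotopy tower computes the nilpotent completion. This extends [TW] in the case of a disc, and it is the case in which the layers carry the Lie structure studied in [Ko].

## 4. Punctured loops

We now apply Proposition 3.1 to a different tower of excisive functors, all of which visibly vanish on the empty set. It is a version of the Eilenberg–Moore resolution of the free loop space, arranged like Goodwillie's punctured knots model so that it keeps a cyclic symmetry.

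### 4.1. The model

For a space $X$ over $M$ and a finite set $S\subset S^1$, define the homotopy pullback
$$L_S(X)=LM\times_{\mathrm{Map}(S^1\setminus S,\,M)}\mathrm{Map}(S^1\setminus S,\,X).$$
Its points are loops in $M$ together with a lift to $X$ away from $S$. We have $L_\emptyset(X)\simeq LX$, and restriction gives maps $L_S(X)\to L_{S'}(X)$ for $S\subseteq S'$. For a set $Z\subset S^1$ of finite cardinality $z\geq1$, put
$$F_Z(X)=\lim_{\emptyset\neq S\subseteq Z}\Sigma^\infty_+L_S(X).$$

**Lemma 4.1.**

1. *The functor $F_Z$ is $z$-excisive, and $F_Z(\emptyset)=0$.*
2. *If $X\to M$ is $m$-connected with $m\geq2$, then $\Sigma^\infty_+LX\to F_Z(X)$ is $z(m-1)$-connected.*

*Proof.* (1) If $|S|=s\geq1$, then $S^1\setminus S$ consists of $s$ open arcs. Hence $L_S(X)$ is equivalent to the homotopy pullback $LM\times_{M^s}X^s$. In particular $L_S(\emptyset)$ is empty.

Homotopy pullback preserves homotopy pushouts. So the functor
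$$(X_1,\dots,X_s)\longmapsto\Sigma^\infty_+\big(LM\times_{M^s}(X_1\times\dots\times X_s)\big)$$
is $1$-excisive in each variable, and its diagonal is $s$-excisive [G2, §3]. Thus $F_Z$ is a limit of $z$-excisive functors, and is itself $z$-excisive.

(2) Let $t,t'\in Z\setminus S$ be distinct, and put $O=S^1\setminus S$. The open sets $O\setminus t$ and $O\setminus t'$ cover $O$ and meet in $O\setminus\{t,t'\}$. Mapping out of this homotopy pushout shows that the $z$-cube $S\mapsto L_S(X)$ is strongly cartesian.

Up to homotopy, $O$ is obtained from $O\setminus t$ by attaching a $1$-cell. So a fibre of $L_S(X)\to L_{S\cup t}(X)$ is the space of paths between two points in a fibre of $X\to M$. Such a space is $(m-2)$-connected. Hence every edge of the cube is $(m-1)$-connected.

By the dual Blakers–Massey theorem [G2, Theorem 2.4], the cube is $(z-1+z(m-1))$-cocartesian, and it remains so after applying $\Sigma^\infty_+$. Finally, a $c$-cocartesian $z$-cube of spectra is $(c-z+1)$-cartesian. ∎

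### 4.2. Convergence for topological cyclic homology

Call a spectrum-valued homotopy functor $F$ *negligible* if $T_\infty F^c(M)\simeq0$. The operation $F\mapsto T_\infty F^c(M)$ is a limit. So negligible functors are closed under arbitrary limits, and under cofibres. They need not be closed under infinite colimits, and homotopy orbits require a separate argument.

**Lemma 4.2.** *The functor $THH$ is negligible, and so is $THH_{hC_p}$ for every prime $p$.*

*Proof.* Let $Z_r\subset S^1$ be the group of $p^r$-th roots of unity, for $r\geq1$. These sets are nested and invariant under rotation by $C_p$. So, by (T1), the functors $F_{Z_r}$ form a $C_p$-equivariant tower under $THH$.

Let $X\to M$ be $2$-connected. By Lemma 4.1(2), the map $THH(X)\to F_{Z_r}(X)$ is $p^r$-connected. Homotopy orbits preserve connectivity, so
$$THH(X)\simeq\lim_rF_{Z_r}(X),\qquad THH(X)_{hC_p}\simeq\lim_r\big(F_{Z_r}(X)_{hC_p}\big).$$

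Homotopy orbits of spectra also preserve finite limits. Hence both $F_{Z_r}$ and $(F_{Z_r})_{hC_p}$ are $p^r$-excisive and vanish on $\emptyset$. Now apply Proposition 3.1(2) with $V=M$. ∎

*Proof of Theorem C(2).* The functors $THH^{hS^1}$ and $THH^{hC_p}$ are negligible, being limits of negligible functors. The natural cofibre sequence
$$THH_{hC_p}\longrightarrow THH^{hC_p}\longrightarrow THH^{tC_p}$$
and Lemma 4.2 show that $THH^{tC_p}$ is negligible. Hence so is the limit $\prod_p(THH^{tC_p})^{hS^1}$. By (T2), the functor $TC$ is negligible.

The functor $\Sigma^\infty_+$ is $1$-excisive and vanishes on $\emptyset$, so it is negligible by Proposition 3.1(1). Therefore $Wh^{TC}$ is negligible as well. ∎

## 5. Calculi

### 5.1. Isotopy calculus for concordances

*Proof of Theorem B(2).* The map is the composite
$$T_kC(M)\longrightarrow T_k\mathcal C(M)\simeq\Omega^{\infty+2}T_k\overline{Wh}(M)\longrightarrow\Omega^{\infty+2}Q_k(M).$$
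By Theorem C(1) and (H3), the map $T_kWh^c(M)\to P_kWh(\emptyset)$ is $(d-2k-1)$-connected. Passing to cofibres of the maps to $Wh(M)$ gains one degree, and $\Omega^{\infty+2}$ loses two. So the last arrow is $(d-2k-2)$-connected.

For the first arrow we apply Lemma 2.2 to $CE(-,M)\to\mathcal{CE}(-,M)$. For $j=0$ both spaces are contractible. For $j\geq1$, regard the $(j+1)$-cube
$$CE(U_\bullet,M)\longrightarrow\mathcal{CE}(U_\bullet,M)$$
as a map of $j$-cubes, in the direction that forgets the disc $B_j$. The initial vertex $CE(U_{\underline{j-1}},M)$ of the target cube is connected. It therefore suffices to estimate the cube of fibres over the standard embedding [G2, §1].

By isotopy extension, this cube of fibres is
$$CE(B_j,M_S)\longrightarrow\mathcal{CE}(B_j,M_S),\qquad S\subseteq\underline{j-1}.$$
It is the infinite composite of the maps of cubes in Theorem 2.3, with $r=j-1$. So we may take $c_j=2d-5+(j-1)(d-2)$. Then
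$$c_j-jd=d-2j-3\geq d-2k-3,$$
and the first arrow is $(d-2k-3)$-connected. ∎

*Proof of Corollary 1.1.* (1) By Theorem B(1), the trace factors as
$$C(M)\to T_\infty C(M)\to T_\infty\mathcal C(M).$$
This gives the first claim. If $\mathrm{trc}(x)=0$, then $x$ vanishes in $\pi_{i+2}Q_k(M)$ for every $k$, by Theorem A. The map in Theorem B(2) is injective on $\pi_i$ for $i<d-2k-3$, which gives the second claim.

(2) In the stable range [Ig] we have $\pi_iC(M)\cong\pi_{i+2}Wh(M)$. By (1), it suffices to show that the trace has finite kernel on this group.

A basepoint of $M$ splits the trace for $M$ as the sum of the trace for a point and a map of reduced parts. The latter is an equivalence, by (T3) applied to $*\to M$. So it remains to treat a point.

The groups $\pi_*Wh(*)$ are finitely generated [Dw]. The trace from $Wh(*)$ to the $p$-completion of $Wh^{TC}(*)$ is rationally injective on homotopy groups when $p$ is an odd regular prime [BHM; Ro]. Taking $p=3$ shows that the kernel is finite. ∎

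The same method applies to $h$-cobordisms. Define a *formal product structure* on $W\in H(M)$ to be a lift of $W$ to $\lim_k\lim_{U\in\mathcal D_k}H(U^c)$. As in (3), this is a coherent choice of concordance embeddings $U\times I\to W$. Every product structure gives a formal one.

**Proposition 5.1.** *If $W$ has a formal product structure, then the trace of its Whitehead torsion vanishes in $\pi_1Wh^{TC}(M)$. If in addition $\pi=\pi_1M$ is finite, then the Whitehead torsion of $W$ has finite order.*

*Proof.* The map $\pi_0H(M)\to\pi_1Wh(M)$ is the Whitehead torsion. A formal product structure lifts its trace to $\pi_1T_\infty(Wh^{TC})^c(M)$, and this group vanishes by Theorem C(2).

Now let $\pi$ be finite. Then $\pi_1\Sigma^\infty_+M$ is finite and $\pi_1A(M)=K_1(\mathbb Z\pi)$. By linearisation, it suffices to show that $K_1(\mathbb Z\pi)\to\pi_1TC(\mathbb Z\pi)^\wedge_p$ has finite kernel for some prime $p$.

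The target is the $p$-completion of $K_1(\mathbb Z_p\pi)$ [HM]. The map $K_1(\mathbb Z\pi)\to K_1(\mathbb Z_p\pi)$ has kernel contained in the finite group $SK_1(\mathbb Z\pi)$. Finally, $K_1(\mathbb Z_p\pi)$ is the product of a finite group and a finitely generated $\mathbb Z_p$-module [Ol, Chapter 2], so the completion map has finite kernel too. ∎

**Remark 5.2.** Let $M=D^d$. Then $Q_1(M)=0$, and for $k\geq2$ the fibre of $Q_k(M)\to Q_{k-1}(M)$ is
$$\Sigma\big(\partial_kA\wedge(\mathbb S^{-1})^{\wedge k}\big)_{h\Sigma_k}.$$
The derivative $\partial_kA$ is a wedge of copies of $\mathbb S^{1-k}$, indexed by the cyclic orders on $k$ letters [G3, §9]. Cyclic words thus take the place of the Lie words in [Ko].

It follows that $Q_k(D^d)$ has finite homotopy groups in positive degrees. So the Borel classes have finite order in each $Q_k(D^d)$. By Theorem A and the proof of Corollary 1.1, these orders tend to infinity with $k$.

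### 5.2. Isotopy calculus for diffeomorphisms

The usual tower for diffeomorphisms of $M\times I$ maps to our tower by restriction to arcs.

**Lemma 5.3.** *For $N=M\times I$ there is a commutative square*
$$\begin{array}{ccc}
\mathrm{Diff}_\partial(N)&\longrightarrow&C(M)\\
\downarrow&&\downarrow\\
T_\infty\mathrm{Emb}_\partial(N,N)&\longrightarrow&T_\infty C(M).
\end{array}$$

*Proof.* For $U\in\bigcup_k\mathcal D_k$ put
$$\widehat U=(U\times I)\cup M\times\big([0,\tfrac14]\cup[\tfrac34,1]\big).$$
This is a collar of $\partial N$ with one $1$-handle attached for each disc of $U$. Since $1\leq\dim N-3$, the convergence theorem [GW; GK] gives $\mathrm{Emb}_\partial(\widehat U,N)\simeq T_\infty\mathrm{Emb}_\partial(\widehat U,N)$. The bottom map is the composite
$$T_\infty\mathrm{Emb}_\partial(N,N)\to\lim_UT_\infty\mathrm{Emb}_\partial(\widehat U,N)\simeq\lim_U\mathrm{Emb}_\partial(\widehat U,N)\to\lim_UCE(U,M).$$
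All maps involved are restrictions, so the square commutes. ∎

*Proof of Corollary 1.2.* First let $N=D^n$, with $n$ large compared with $i$. The group $\pi_i\mathrm{Diff}_\partial(D^n)$ is finitely generated [Ku], and it is finite for even $n$ [FH].

For odd $n$, consider the fibre sequence
$$\mathrm{Diff}_\partial(D^n)\to C(D^{n-1})\to\mathrm{Diff}_\partial(D^{n-1}).$$
Since $\pi_{i+1}\mathrm{Diff}_\partial(D^{n-1})$ is finite, the map $\pi_i\mathrm{Diff}_\partial(D^n)\to\pi_iC(D^{n-1})$ has finite kernel. Lemma 5.3 and Corollary 1.1(2) now give the claim for the disc.

In general, let $\Phi(N)$ be the fibre of $\mathrm{Diff}_\partial(N)\to T_\infty\mathrm{Emb}_\partial(N,N)$ over the identity. This is the loop space of the Disc-structure space of Krannich and Kupers. Their $2$-type invariance theorem [KK, §5] shows that for a simply connected spin manifold $N$ of dimension $n\geq5$, an embedding $D^n\subset N$ induces an equivalence $\Phi(D^n)\simeq\Phi(N)$.

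The kernel that we want is the image of $\pi_i\Phi(N)\to\pi_i\mathrm{Diff}_\partial(N)$. It is therefore the image of the corresponding kernel for $D^n$, under extension by the identity. So it is finite. ∎

## References

* [AK] G. Arone, M. Kankaanrinta, *A functorial model for iterated Snaith splitting with applications to calculus of functors*, Fields Inst. Commun. 19 (1998).
* [BGT] A. Blumberg, D. Gepner, G. Tabuada, *A universal characterization of higher algebraic K-theory*, Geom. Topol. 17 (2013).
* [BHM] M. Bökstedt, W.-C. Hsiang, I. Madsen, *The cyclotomic trace and algebraic K-theory of spaces*, Invent. Math. 111 (1993).
* [DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.
* [Dw] W. Dwyer, *Twisted homological stability for general linear groups*, Ann. of Math. 111 (1980).
* [FH] F. T. Farrell, W.-C. Hsiang, *On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds*, Proc. Sympos. Pure Math. 32 (1978).
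* [G0] T. Goodwillie, *A multiple disjunction lemma for smooth concordance embeddings*, Mem. Amer. Math. Soc. 431 (1990).
* [G1] T. Goodwillie, *Calculus I: The first derivative of pseudoisotopy theory*, K-Theory 4 (1990).
* [G2] T. Goodwillie, *Calculus II: Analytic functors*, K-Theory 5 (1992).
* [G3] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).
* [G4] T. Goodwillie, *The differential calculus of homotopy functors*, Proc. ICM Kyoto (1990).
* [GIMM] T. Goodwillie, K. Igusa, C. Malkiewich, M. Merling, *On the functoriality of the space of equivariant smooth h-cobordisms*, arXiv preprint (2023).
* [GK] T. Goodwillie, J. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).
* [GKK] T. Goodwillie, M. Krannich, A. Kupers, *Stability of concordance embeddings*, Proc. Roy. Soc. Edinburgh Sect. A 154 (2024).
* [GKW] T. Goodwillie, J. Klein, M. Weiss, *Spaces of smooth embeddings, disjunction and surgery*, Surveys on Surgery Theory 2 (2001).
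* [GW] T. Goodwillie, M. Weiss, *Embeddings from the point of view of immersion theory II*, Geom. Topol. 3 (1999).
* [HM] L. Hesselholt, I. Madsen, *On the K-theory of finite algebras over Witt vectors of perfect fields*, Topology 36 (1997).
* [Ig] K. Igusa, *The stability theorem for smooth pseudoisotopies*, K-Theory 2 (1988).
* [KK] M. Krannich, A. Kupers, *The Disc-structure space*, Forum Math. Pi 12 (2024).
* [Ko] D. Kosanović, *Lie structures in homotopy and isotopy calculi*, arXiv:2505.01375.
* [KP] L. Kenigsberg, N. Porcelli, *Obstructions to homotopy invariance of loop coproduct via parametrised fixed-point theory*, arXiv preprint (2024).
* [Ku] A. Kupers, *Some finiteness results for groups of automorphisms of manifolds*, Geom. Topol. 23 (2019).
* [LM] A. Lindenstrauss, R. McCarthy, *On the Taylor tower of relative K-theory*, Geom. Topol. 16 (2012).
* [ME] S. Muñoz-Echániz, *A Weiss–Williams theorem for spaces of embeddings and the homotopy type of spaces of long knots*, arXiv preprint (2023).
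* [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
* [NSa] F. Naef, P. Safronov, *Simple homotopy invariance of the loop coproduct*, arXiv preprint (2024).
* [Ol] R. Oliver, *Whitehead groups of finite groups*, Cambridge Univ. Press, 1988.
* [Ra] S. Raskin, *On the Dundas–Goodwillie–McCarthy theorem*, arXiv:1807.06709.
* [Ro] J. Rognes, *The smooth Whitehead spectrum of a point at odd regular primes*, Geom. Topol. 7 (2003).
* [TW] S. Tillmann, M. Weiss, *Occupants in manifolds*, Contemp. Math. 682 (2017).
* [W] M. Weiss, *Embeddings from the point of view of immersion theory I*, Geom. Topol. 3 (1999).
* [WJR] F. Waldhausen, B. Jahren, J. Rognes, *Spaces of PL manifolds and categories of simple maps*, Ann. of Math. Studies 186 (2013).
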